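\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\title{Bounded polynomial interpolation on arbitrary compact sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on every compact subset of $\C^d$, polynomials of degree $n$ interpolate at a set of nodes of density arbitrarily close to the critical one, with a bound independent of $n$ and of the compact set. This extends Bernstein's theorem for the interval, and results of Marzo, Lev and Ortega-Cerd\`a for spheres and positive line bundles, to sets without any regularity. We also prove the corresponding statement in $L^p$ of an arbitrary measure, and construct uniformly convergent interpolation processes on all compact subsets of $\R^d$.
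\end{abstract}

\section{Introduction}

Let $K$ be a nonempty compact subset of $\C^d$, with supremum norm $\|\cdot\|_K$. Let $\cP_n$ denote the polynomials of total degree at most $n$, and put $N_n=\dim \cP_n|_K$. An \emph{interpolation operator of degree $n$} for a finite set $B\subseteq K$ is a linear map $T:\ell^\infty(B)\to\cP_n|_K$ such that $Tg=g$ on $B$. If we write $Tg=\sum_{j\in B}g(j)L_j$, then
\[
\|T\|=\max_{z\in K}\sum_{j\in B}|L_j(z)|.
\]
Such an operator can exist only if $|B|\le N_n$. We call $|B|/N_n$ the \emph{density} of $B$, so that the critical density is $1$.

At the critical density, Fekete points give $\|T\|\le N_n$ on every $K$ (see \cite{BBCL}), while G. Faber's theorem says that on an interval $\|T\|\ge c\log n$ for all choices of nodes. S. Bernstein \cite{Be} discovered in 1932 that on the interval the divergence disappears once an arbitrarily small proportion of the nodes is given up. The arrays on the interval that allow this were later described by P. Erd\H os \cite{Er} and by Erd\H os, A. Kro\'o and J. Szabados \cite{EKS}.

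Bernstein's theorem suggests two properties that a compact set may have:
\begin{itemize}
\item[(BI)] for each $\eps>0$ there are sets $B_n\subseteq K$ with $|B_n|\ge\lfloor(1-\eps)N_n\rfloor$ and interpolation operators $T_n$ of degree $n$ for $B_n$ with $\sup_n\|T_n\|<\infty$,
\item[(CI)] in addition, $T_n(f|_{B_n})\to f$ uniformly for every $f\in C(K)$.
\end{itemize}

In several variables, interpolating arrays of nearly critical density were constructed by J. Marzo and J. Ortega-Cerd\`a on spheres \cite{MO}, and by N. Lev and Ortega-Cerd\`a for positive line bundles with smooth metrics \cite{LO}. For the real ball, and for necessary density conditions on real varieties and convex domains, see \cite{AMO,BO}. The method of \cite{MO,LO} is to multiply the Lagrange polynomials of Fekete points by well localized polynomials of degree $\eps n$. It depends on the geometry of the set, and Remark \ref{rem:lac} shows that such localized polynomials need not exist.

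For a general $K$, John's ellipsoid and restricted invertibility \cite{BT,SS} give density $1-\eps$ with norm $O(\sqrt{N_n}/\eps)$. By squaring polynomials of degree $n/2$, they also give a bounded norm at density about $2^{-d}$. To our knowledge it has remained undecided whether (BI) always holds, even for compact subsets of the line. Our main result is that it does, with a bound that ignores the set altogether. Throughout, $C_d$ and $c_d$ are positive constants that depend only on $d$.

\begin{theorem}\label{main}
Let $K\subseteq\C^d$ be compact, $n\ge1$ and $0<\eps<1$. There is a set $B\subseteq K$ with $|B|\ge\lfloor(1-\eps)N_n\rfloor$ that has an interpolation operator of degree $n$ and norm at most $C_d\,\eps^{-(d+5)/2}$.
\end{theorem}

Some power of $1/\eps$ is necessary (Remark \ref{rem:lower}), but we do not claim that ours is the best one.

The plan of the proof comes from the work of A. Aleman, M. Hartz, J. McCarthy and S. Richter on complete Pick spaces \cite{AHMR}. They write an interpolating function as the product of a row, a diagonal matrix and a column. The column separates the nodes. The row only has to be bounded and to have the right entry in one slot at each node, and they obtain it from the Marcus--Spielman--Srivastava theorem \cite{MSS}. We use the same factorization and the same theorem, with a column of degree $n-m$ and a row of degree $m\approx\eps n$. In our setting there is no Pick property, and no Hilbert space is given in advance. The new step is to choose two Hilbert space norms by a fixed point argument, so that the growth of one reproducing kernel cancels that of the other.

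In Section \ref{secLp} we turn to integral norms. Here, as in \cite{MO}, a set is regarded as interpolating if the restriction map is both bounded and onto.

\begin{theorem}\label{Lp}
Let $\nu$ be a finite positive Borel measure with compact support $K\subseteq\C^d$. Let $1\le p<\infty$, $n\ge1$ and $0<\eps<1$. There are a set $B\subseteq K$ with $|B|\ge\lfloor(1-\eps)N_n\rfloor$ and weights $\lambda_j>0$, $j\in B$, such that the restriction map
\[
R:(\cP_n|_K,\|\cdot\|_{L^p(\nu)})\to\ell^p(B,\lambda)
\]
has norm at most $C_d\,\eps^{-4/p}$ and has a linear right inverse of norm at most $C_d\,\eps^{-(d+5)/2}$.
\end{theorem}

No doubling condition on $\nu$ is assumed. The two bounds force $\lambda_j^{1/p}$ to be comparable to $\min\{\|P\|_{L^p(\nu)}:P\in\cP_n,\ P(j)=1\}$, so the weights are the usual ones.

Property (CI) requires the polynomials to be dense in $C(K)$. For real sets we obtain it, together with Jackson's rate of convergence.

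\begin{theorem}\label{conv}
Let $K\subseteq\R^d$ be compact and $0<\eps<1$. There are sets $B_n\subseteq K$ with $|B_n|\ge\lfloor(1-\eps)N_n\rfloor$ and interpolation operators $T_n$ of degree $n$ for $B_n$ such that
\[
\|T_n\|\le C,\qquad \|f-T_n(f|_{B_n})\|_K\le \frac{C\,\diam(K)\Lip(f)}{n}
\]
for all Lipschitz functions $f$ on $K$, where $C=C(d,\eps)$. In particular, $K$ has property {\rm(CI)}.
\end{theorem}

We prove Theorem \ref{conv} in Section \ref{secApp}, where we also draw a consequence for the geometry of polynomial spaces and state what remains open. The companion problem of finding small norming sets, for which see \cite{BBCL,DP,PV}, is not treated here.

\section{Background}

\subsection{Spaces of functions on finite sets}

Let $X$ be a finite set and let $V\subseteq\C^X$ be a subspace that contains the constants. A \emph{weight} is an element $a\in(0,\infty)^X$. We write $V_a$ for $V$ with the norm $\|f\|^2=\sum_x a_x|f(x)|^2$. If $k_x$ is the reproducing kernel of $V_a$ at $x$, we put
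\[
\hat k_x=k_x/\|k_x\|,\qquad \sigma_x(V,a)=a_x\|k_x\|^2 .
\]
These numbers depend continuously on $a$. Let $u\otimes u$ denote the operator $f\mapsto\la f,u\ra u$. The definition of the norm says that the vectors $\sqrt{a_x}\,k_x$ form a Parseval frame, that is,
\begin{equation}\label{pars}
\sum_{x\in X}\sigma_x(V,a)\,\hat k_x\otimes\hat k_x=I .
\end{equation}
The part of this sum over a set $E\subseteq X$ is a positive contraction of rank $\dim V|_E$. Taking traces, we get
\begin{equation}\label{rank}
\sum_{x\in E}\sigma_x(V,a)\le\dim V|_E,
\end{equation}
with equality for $E=X$. In particular $\sigma_x(V,a)\le1$.

The next lemma is D. R. Lewis's change of density \cite{Le}. We include a proof because we need continuous dependence on the data.

\begin{lemma}\label{lewis}
Let $1\le p<\infty$. There is a continuous map $\omega\mapsto a(\omega)$ from weights to weights such that the kernel of $V_{a(\omega)}$ satisfies
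\[
\sigma_x(V,a(\omega))=\omega_x\|k_x\|^p,\qquad x\in X.
\]
\end{lemma}

\begin{proof}
Identify $V$ with $\C^N$, so that $f(x)=\la f,v_x\ra$ for nonzero vectors $v_x$ that span $\C^N$. For positive definite matrices $A$ let
\[
F_\omega(A)=\frac2p\sum_x\omega_x\la Av_x,v_x\ra^{p/2}-\log\det A .
\]
The sum is at least $c\|A\|^{p/2}$, with $c>0$ locally uniform in $\omega$. Hence the sublevel sets of $F_\omega$ are compact in the positive definite cone, locally uniformly in $\omega$.

Two distinct positive definite matrices lie on a curve $A_t=De^{tS}D^*$, with $D$ invertible and $S\ne0$ Hermitian. Along this curve $\log\det A_t$ is affine. The function $\la A_tv_x,v_x\ra$ is a positive combination of real exponentials, so it is log-convex. Its $p/2$-th power is therefore convex, and it is strictly convex unless $SD^*v_x=0$. This cannot happen for all $x$. Thus $F_\omega$ has exactly one minimizer $A$, and uniqueness and compactness show that $A$ is continuous in $\omega$.

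At the minimizer,
\[
A^{-1}=\sum_x a_x\,v_x\otimes v_x,\qquad\text{where } a_x=\omega_x\la Av_x,v_x\ra^{p/2-1}.
\]
So the squared norm in $V_a$ is $\la A^{-1}f,f\ra$, and $\|k_x\|^2=\la Av_x,v_x\ra$. The lemma follows.
\end{proof}

Apart from $\cP_i\cP_j\subseteq\cP_{i+j}$, the only property of polynomials needed for Theorems \ref{main} and \ref{Lp} is the following inequality. It goes back to Macaulay; see also \cite{NW}.

\begin{lemma}\label{hilb}
For every $E\subseteq\C^d$, the ratio $\dim\cP_n|_E\big/\binom{n+d}{d}$ is non-increasing in $n$.
\end{lemma}

\begin{proof}
Give the monomials the graded lexicographic order. Let $S_n$ be the set of exponents $\alpha$ with $|\alpha|\le n$ such that $z^\alpha|_E$ is not a linear combination of earlier monomials. Then $|S_n|=\dim\cP_n|_E$. If $\alpha\in S_n$ and $\alpha_i>0$, then $\alpha-e_i\in S_{n-1}$. Therefore
\begin{align*}
n|S_n|&=\sum_{\alpha\in S_n}\Big(n-|\alpha|+\sum_{i=1}^d\alpha_i\Big)\\
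&\le\sum_{\beta\in S_{n-1}}\Big(n-|\beta|+\sum_{i=1}^d(\beta_i+1)\Big)=(n+d)|S_{n-1}|.\qedhere
\end{align*}
\end{proof}

\subsection{Selection theorems}

We shall use two results on vectors in a finite dimensional complex Hilbert space. The first is \cite[Theorem 1.4]{MSS}.

\begin{theorem}[Marcus, Spielman, Srivastava]\label{mss}
Let $z_1,\dots,z_L$ be independent random vectors, each taking finitely many values. Suppose that $\sum_i\mathbb E\,z_i\otimes z_i\le I$ and $\mathbb E\|z_i\|^2\le\delta^2$ for all $i$, where $\delta>0$. Then $\sum_i z_i\otimes z_i\le(1+\delta)^2I$ with positive probability.
\end{theorem}

In \cite{MSS} the expected sum is equal to $I$. One reduces to that case by adjoining short deterministic vectors.

The second result is the form of the Bourgain--Tzafriri theorem \cite{BT} given in \cite[Theorem 2]{SS}. It is stated there for real vectors, and the proof applies to complex vectors with adjoints in place of transposes.

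\begin{theorem}[Spielman, Srivastava]\label{ss}
Let $v_1,\dots,v_L$ be unit vectors with $\sum_i v_i\otimes v_i\le MI$, and let $0<\delta<1$. There is a set $J\subseteq\{1,\dots,L\}$ with $|J|\ge\lfloor(1-\delta)^2L/M\rfloor$ such that
\[
\Big\|\sum_{i\in J}c_iv_i\Big\|^2\ge\delta^2\sum_{i\in J}|c_i|^2
\]
for all scalars $c_i$.
\end{theorem}

\section{The proof of Theorem \ref{main} and some remarks}

We begin with the fixed point argument. When the map $\tau$ below is constant, the lemma is a version of the radial isotropic position of F. Barthe \cite{Ba} and J. Forster \cite{Fo}. For us it is essential that $\tau$ may depend on the weight that is being chosen.

\begin{lemma}\label{fixed}
Let $W\subseteq\C^X$ be a subspace that contains the constants, and let $0<\rho_0<\rho$. Let $\tau$ be a continuous map from weights to $[0,\infty)^X$ such that
\[
\sum_{x\in E}\tau_x(b)\le\rho_0\dim W|_E
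\]
for all weights $b$ and all $E\subseteq X$. Then there is a weight $b$ with $\tau_x(b)\le\rho\,\sigma_x(W,b)$ for all $x\in X$.
\end{lemma}

\begin{proof}
For each nonempty $E\subseteq X$, choose a subspace $W_E\subseteq W$ that the restriction map carries bijectively onto $W|_E$. There is a constant $C$ such that
\[
\sum_{x\notin E}|f(x)|^2\le C\sum_{x\in E}|f(x)|^2
\]
for all $E$ and all $f\in W_E$. Fix $\theta>1$ with $\rho/(1+C/\theta)>\rho_0$.

Suppose that $b_x\ge\theta b_y$ whenever $x\in E$ and $y\notin E$. Then every $f\in W_E$ of norm one in $W_b$ satisfies $\sum_{x\in E}b_x|f(x)|^2\ge(1+C/\theta)^{-1}$. Summing over an orthonormal basis of $W_E$, we obtain
\begin{equation}\label{gap}
\rho\sum_{x\in E}\sigma_x(W,b)>\rho_0\dim W|_E .
\end{equation}

Let $\Theta=\theta^{|X|}$. Define a continuous self-map of the cube $[1,\Theta]^X$ by replacing each $b_x$ with the point of $[1,\Theta]$ nearest to $b_x+\tau_x(b)-\rho\,\sigma_x(W,b)$. By Brouwer's theorem it has a fixed point $b$. At this point
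\[
\tau_x(b)\le\rho\,\sigma_x(W,b)\ \text{ if } b_x<\Theta,\qquad
\tau_x(b)\ge\rho\,\sigma_x(W,b)\ \text{ if } b_x>1 .
\]
It remains to see that no coordinate equals $\Theta$. If one did, then one of the $|X|$ intervals $[\theta^i,\theta^{i+1})$, $0\le i<|X|$, would contain no coordinate of $b$. The set $E=\{x:b_x\ge\theta^{i+1}\}$ would then be nonempty and satisfy \eqref{gap}. Since $b_x>1$ on $E$, we would get $\sum_{x\in E}\tau_x(b)>\rho_0\dim W|_E$, contrary to the hypothesis.
\end{proof}

\begin{proposition}\label{pair}
Let $V,W\subseteq\C^X$ be subspaces that contain the constants, and suppose that $\dim V|_E\le\rho_0\dim W|_E$ for all $E\subseteq X$. Let $\rho>\rho_0$, let $1\le p<\infty$, and let $\nu$ be a weight. Then there are weights $a,b$ with the following property. If $k$ and $s$ are the kernels of $V_a$ and $W_b$, and
\[
\tau_x=\sigma_x(V,a),\qquad h(x)=\|k_x\|\,\|s_x\|,
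\]
then
\begin{equation}\label{three}
\sum_x\tau_x\,\hat k_x\otimes\hat k_x=I,\qquad
\sum_x\tau_x\,\hat s_x\otimes\hat s_x\le\rho I,\qquad
\tau_x=\nu_xh(x)^p .
\end{equation}
\end{proposition}

\begin{proof}
Given $b$, let $s$ be the kernel of $W_b$, put $\omega_x=\nu_x\|s_x\|^p$, and let $a=a(\omega)$ be the weight from Lemma \ref{lewis}. Then $\tau_x(b)=\sigma_x(V,a)$ is continuous in $b$, and the first and third relations in \eqref{three} hold for every $b$. By \eqref{rank}, the map $\tau$ satisfies the hypothesis of Lemma \ref{fixed}. For the weight $b$ supplied by that lemma, the second relation follows from \eqref{pars} applied to $W_b$.
\end{proof}

The numbers $\tau_x$ describe a fractional set of nodes of total mass $\dim V$. The next lemma replaces it by an actual set of almost the same size.

\begin{lemma}\label{select}
Let $Y$ be a finite set, let $\tau_x>0$ for $x\in Y$, and suppose that $t=\sum_{x\in Y}\tau_x\ge1/2$. Let $(v_x)$ and $(y_x)$ be families in two finite dimensional Hilbert spaces with $\|v_x\|=1$, $\|y_x\|\le1$ and
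\[
\sum_{x\in Y}\tau_x\,v_x\otimes v_x\le I,\qquad\sum_{x\in Y}\tau_x\,y_x\otimes y_x\le I .
\]
For $0<\delta\le1/5$ there is $B\subseteq Y$ with $|B|\ge\lfloor(1-5\delta)t\rfloor$ such that
\[
\Big\|\sum_{j\in B}c_jv_j\Big\|^2\ge\delta^2\sum_{j\in B}|c_j|^2\ \text{ for all } (c_j),
\qquad\sum_{j\in B}y_j\otimes y_j\le4\delta^{-3}I .
\]
\end{lemma}

\begin{proof}
Put $L=\lceil t/\delta^2\rceil$, so that $\delta^{-2}\le L/t\le2\delta^{-2}$. Let $x_1,\dots,x_L$ be independent random points of $Y$ with distribution $\tau/t$, and set
\[
z_i=\Big(\frac{t}{(1+\delta)L}\Big)^{1/2}\big(v_{x_i}\oplus\sqrt\delta\,y_{x_i}\big).
\]
Then $\|z_i\|^2\le\delta^2$. Also $\sum_i\mathbb E\,z_i\otimes z_i\le I$, because
\[
\sum_x\tau_x\big|\la f,v_x\ra+\sqrt\delta\la g,y_x\ra\big|^2
\le\big(\|f\|+\sqrt\delta\|g\|\big)^2\le(1+\delta)\big(\|f\|^2+\|g\|^2\big).
\]
Choose an outcome that satisfies the conclusion of Theorem \ref{mss}, and compress to the two summands. This gives
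\[
\sum_iv_{x_i}\otimes v_{x_i}\le(1+\delta)^3\frac Lt\,I,\qquad
\sum_iy_{x_i}\otimes y_{x_i}\le\frac{(1+\delta)^3L}{\delta t}\,I\le4\delta^{-3}I .
\]
Now apply Theorem \ref{ss} to the vectors $v_{x_i}$. It yields a set $J$ with
\[
|J|\ge\lfloor(1-\delta)^2(1+\delta)^{-3}t\rfloor\ge\lfloor(1-5\delta)t\rfloor .
\]
The selected vectors are linearly independent, so the points $x_i$, $i\in J$, are distinct. They form the required set $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The unit ball of $\cP_n|_K$ is equicontinuous, so there is a finite set $X\subseteq K$ with $\|P\|_K\le2\|P\|_X$ for all $P\in\cP_n$. In particular, restriction identifies $\cP_n|_K$ with $\cP_n|_X$. Put
\begin{equation}\label{param}
\delta=\frac\eps7,\quad m=\Big\lfloor\frac{\delta n}d\Big\rfloor,\quad
V=\cP_{n-m}|_X,\quad W=\cP_m|_X,\quad\rho=\Big(\frac{2d}\delta\Big)^d .
\end{equation}
By Lemma \ref{hilb},
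\begin{equation}\label{dimV}
\dim V\ge N_n\prod_{i=1}^d\frac{n-m+i}{n+i}\ge\Big(1-\frac mn\Big)^dN_n\ge(1-\delta)N_n .
\end{equation}
Since $m\le n-m$, the same lemma shows that for every nonempty $E\subseteq X$,
\[
\frac{\dim V|_E}{\dim W|_E}\le\prod_{i=1}^d\frac{n-m+i}{m+i}
\le\Big(1+\frac n{m+1}\Big)^d\le\Big(1+\frac d\delta\Big)^d<\rho .
\]

Choose $p\ge 1$ so large that $(\delta/|X|)^{1/p}\ge1/2$, and apply Proposition \ref{pair} with $\nu\equiv1$. Then $h(x)=\tau_x^{1/p}$. Hence
\begin{equation}\label{hbound}
h\le1\ \text{ on } X,\qquad h\ge1/2\ \text{ on } Y=\{x:\tau_x\ge\delta/|X|\}.
\end{equation}
By \eqref{dimV}, the total mass of $\tau$ on $Y$ is at least $\dim V-\delta\ge(1-2\delta)N_n$. We may therefore apply Lemma \ref{select} to $v_x=\hat k_x$ and $y_x=\rho^{-1/2}\hat s_x$. We obtain a set $B\subseteq Y$ with
\[
|B|\ge\lfloor(1-5\delta)(1-2\delta)N_n\rfloor\ge\lfloor(1-\eps)N_n\rfloor .
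\]

The operator $S:\ell^2(B)\to V_a$ given by $Se_j=\hat k_j$ is bounded below by $\delta$. So $S(S^*S)^{-1}$ has norm at most $1/\delta$, and the functions $\phi_j=S(S^*S)^{-1}e_j$ satisfy
\begin{equation}\label{column}
\la\phi_j,\hat k_i\ra=\delta_{ij}\quad(i,j\in B),\qquad
\sum_{j\in B}\phi_j\otimes\phi_j\le\delta^{-2}I .
\end{equation}
Consider the column $\Phi=(\phi_j)_{j\in B}$ and the row $\Psi=(\hat s_j)_{j\in B}$. At a node $i\in B$, the column $\Phi(i)$ is $\|k_i\|e_i$, and the $i$-th entry of $\Psi(i)$ is $\|s_i\|$. At any point $x\in X$, \eqref{column} and the last conclusion of Lemma \ref{select} give
\[
\|\Phi(x)\|\le\delta^{-1}\|k_x\|,\qquad\|\Psi(x)\|\le2\sqrt\rho\,\delta^{-3/2}\|s_x\| .
\]

For $g\in\ell^\infty(B)$, let $\Delta(g)$ be the diagonal matrix with entries $g(j)/h(j)$, and define
\begin{equation}\label{T}
Tg=\Psi\,\Delta(g)\,\Phi=\sum_{j\in B}\frac{g(j)}{h(j)}\,\hat s_j\,\phi_j .
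\end{equation}
Each product $\hat s_j\phi_j$ belongs to $\cP_n|_X$, and $Tg(i)=g(i)$ for $i\in B$. Finally, by \eqref{hbound},
\[
|Tg(x)|\le2\|g\|_\infty\cdot2\sqrt\rho\,\delta^{-5/2}h(x)\le4\sqrt\rho\,\delta^{-5/2}\|g\|_\infty,\qquad x\in X .
\]
Passing from $X$ to $K$ costs a factor of $2$. Thus $\|T\|\le8(2d)^{d/2}\delta^{-(d+5)/2}$.
\end{proof}

\begin{remark}\label{rem:lower}
A bound valid for all $K$ must grow at least like $1/\eps$. Let $K$ be the set of $(n+2)$-th roots of unity, so that $N_n=n+1$. Every $P\in\cP_n$ satisfies $\sum_{\zeta\in K}\zeta P(\zeta)=0$. If $P(\zeta)=\bar\zeta$ on $B$, then $|B|\le(n+2-|B|)\|P\|_K$. For $|B|=\lfloor(1-\eps)N_n\rfloor$, the resulting lower bound on $\|T\|$ tends to $(1-\eps)/\eps$ as $n\to\infty$.
\end{remark}

\begin{remark}\label{rem:lac}
The row and the column in \eqref{T} need not be bounded separately, and in general no bounded row of low degree exists. Let $t_i=2^{-i^2}$ and $K=\{0,t_1,t_2,\dots\}$. Lagrange's formula at $0,t_1,\dots,t_m$ gives
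\[
|P(z)-P(0)|\le m2^{-m-1}\|P\|_K,\qquad P\in\cP_m,\quad0\le z\le t_{m+1}.
\]
Suppose that polynomials $Q_j\in\cP_m$, $j\in B$, satisfy $Q_j(j)=1$ and $\sum_j|Q_j|^2\le M^2$ on $K$. All but at most $m$ of the nodes lie in $[0,t_{m+1}]$, and for each of these $|Q_j(0)|\ge1-m2^{-m-1}M$. So $M$ cannot stay bounded when $m$ and $|B|-m$ tend to infinity. This rules out the localized polynomials of \cite{MO,LO} on this set, whatever the nodes are.
\end{remark}

\begin{remark}
Weights cost nothing. If $w$ is positive and continuous on $K$, choose $X$ so that $\|wP\|_K\le2\|wP\|_X$ for $P\in\cP_n$, and take $\nu_x=w(x)^p$. Then \eqref{hbound} holds for $wh$, and we get $\|w\,Tg\|_K\le C_d\,\eps^{-(d+5)/2}\|wg\|_B$. A finite subset of projective space lies in an affine chart. Hence the same result holds for sections of $\mathcal O(n)$ over any compact subset of projective space, with any continuous metric and no assumption on curvature.
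\end{remark}

\section{Interpolation in $L^p$}\label{secLp}

For $p<\infty$ the restriction map is no longer automatically bounded, so the nodes must also satisfy a Carleson measure condition. The following lemma reduces this condition to two Bessel bounds, which Lemma \ref{select} can provide. The comparison of reproducing kernels of two different degrees has been used for norming sets by L. Bos and M. Vianello \cite{BV}.

\begin{lemma}\label{carl}
Let $X\subseteq\C^d$ be finite, let $\nu$ be a weight on $X$, let $1\le p<\infty$, and put $\gamma=2^d+1$. There are Parseval frames $(u_x)_{x\in X}$ and $(w_x)_{x\in X}$ for two Hilbert spaces such that
\[
\sum_x\big(\|u_x\|^2+\|w_x\|^2\big)\le\gamma\dim\cP_n|_X
\]
and the following holds. If $c_x\ge0$, $\sum_xc_x\,u_x\otimes u_x\le\beta I$ and $\sum_xc_x\,w_x\otimes w_x\le\beta I$, then
\[
\sum_xc_x\nu_x|f(x)|^p\le\beta\gamma^{p/2}\sum_x\nu_x|f(x)|^p,\qquad f\in\cP_n .
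\]
\end{lemma}

\begin{proof}
Let $U=\cP_{2n}|_X$ and $W=\cP_n|_X$. By Lemma \ref{hilb}, $\dim U|_E\le2^d\dim W|_E$ for all $E$. For a weight $b$, put
\[
a_x=b_x\big(\nu_x/\sigma_x(W,b)\big)^{2/p},\qquad\tau_x(b)=\sigma_x(U,a).
\]
By \eqref{rank} and Lemma \ref{fixed}, we can choose $b$ so that $\sigma_x(U,a)\le\gamma\,\sigma_x(W,b)$ for all $x$. Let $u_x=\sqrt{a_x}\,k_x$ and $w_x=\sqrt{b_x}\,s_x$, where $k$ and $s$ are the kernels of $U_a$ and $W_b$. These are Parseval frames with $\|u_x\|^2\le\gamma\|w_x\|^2$, and their squared norms add up to $\dim U+\dim W\le\gamma\dim W$.

Given $f\in\cP_n$, put $g=f\sqrt{a/b}$. Then $|g(x)|^p\|w_x\|^2=\nu_x|f(x)|^p$. For $q\in W$ we have $fq\in U$ and $\la fq,u_y\ra=g(y)\la q,w_y\ra$. Taking $q=w_x$ and expanding in the frame $(u_y)$, we find
\[
g(x)\|w_x\|^2=\la fw_x,u_x\ra=\sum_yg(y)\la w_x,w_y\ra\la u_y,u_x\ra .
\]
Let $G(x,y)=|\la w_x,w_y\ra\la u_y,u_x\ra|$. By the Cauchy--Schwarz inequality,
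\[
\sum_yG(x,y)\le\sqrt\gamma\,\|w_x\|^2,\qquad\sum_xc_xG(x,y)\le\beta\sqrt\gamma\,\|w_y\|^2 .
\]
The first bound and H\"older's inequality give
\[
|g(x)|^p\|w_x\|^2\le\gamma^{(p-1)/2}\sum_yG(x,y)|g(y)|^p .
\]
Multiply by $c_x$, sum over $x$, and use the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lp}]
Partition $K$ into finitely many Borel sets of small diameter, discard those of measure zero, and move the mass of each remaining set to one of its points. By equicontinuity, this produces a finite set $X\subseteq K$ and a weight $(\nu_x)$ whose $\ell^p$ norm agrees on $\cP_n$ with the $L^p(\nu)$ norm to within a factor of $2$. It suffices to prove the theorem for this discrete measure.

Keep the notation \eqref{param}, and apply Proposition \ref{pair} with the given $p$ and the weight $(\nu_x)$. Let $(u_x)$ and $(w_x)$ be the frames from Lemma \ref{carl}. Put $\kappa=\delta/\gamma$ and
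\[
Y=\big\{x\in X:\tau_x\ge\kappa\big(\|u_x\|^2+\|w_x\|^2\big)\big\}.
\]
The mass of $\tau$ outside $Y$ is at most $\delta N_n$, so by \eqref{dimV} its mass on $Y$ is at least $(1-2\delta)N_n$. For $x\in Y$, set
\[
y_x=\frac1{\sqrt3}\Big(\rho^{-1/2}\hat s_x\oplus\sqrt{\kappa/\tau_x}\,u_x\oplus\sqrt{\kappa/\tau_x}\,w_x\Big).
\]
Then $\|y_x\|\le1$. Each of the three families inside the parentheses has $\tau$-weighted frame operator at most $I$, so $\sum_{x\in Y}\tau_x\,y_x\otimes y_x\le I$. Lemma \ref{select}, with $v_x=\hat k_x$, gives a set $B$ with $|B|\ge\lfloor(1-\eps)N_n\rfloor$ and functions $\phi_j$ that satisfy \eqref{column}. With $\beta=12\gamma\delta^{-4}$, it also gives
\[
\sum_{j\in B}\hat s_j\otimes\hat s_j\le12\rho\delta^{-3}I,\quad
\sum_{j\in B}\frac{u_j\otimes u_j}{\tau_j}\le\beta I,\quad
\sum_{j\in B}\frac{w_j\otimes w_j}{\tau_j}\le\beta I .
\]

Define $\lambda_j=\nu_j/\tau_j=h(j)^{-p}$. Lemma \ref{carl}, with $c_j=1/\tau_j$ on $B$ and $c_x=0$ elsewhere, shows that $\|R\|\le\beta^{1/p}\sqrt\gamma\le C_d\,\eps^{-4/p}$.

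The operator $T$ in \eqref{T} is a right inverse of $R$. To estimate it, put
\[
H(x,j)=\frac{|\hat s_j(x)\phi_j(x)|}{h(x)}=|\la\hat s_j,\hat s_x\ra\la\phi_j,\hat k_x\ra|,
\qquad M=\sqrt{12\rho}\,\delta^{-5/2}.
\]
By the Cauchy--Schwarz inequality, \eqref{three} and \eqref{column},
\[
\sum_{j\in B}H(x,j)\le M,\qquad\sum_{x\in X}\tau_xH(x,j)\le\sqrt\rho\,\|\phi_j\|\le M .
\]
Since $\nu_xh(x)^p=\tau_x$, H\"older's inequality yields
\[
\sum_x\nu_x|Tg(x)|^p\le M^{p-1}\sum_x\tau_x\sum_{j\in B}H(x,j)\frac{|g(j)|^p}{h(j)^p}
\le M^p\sum_{j\in B}\lambda_j|g(j)|^p .
\]
As $M\le C_d\,\eps^{-(d+5)/2}$, the proof is complete.
\end{proof}

\section{Applications and Questions}\label{secApp}

Interpolation at the nodes of Theorem \ref{main} is compatible with approximation of the best order. If $f\in C(K)$ and $P$ is a best approximation to $f$ from $\cP_n$, then $P+T((f-P)|_B)$ agrees with $f$ on $B$, and its error is at most $(1+\|T\|)\|f-P\|_K$. This procedure uses the values of $f$ away from the nodes. On real sets it can be replaced by a linear one that does not.

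\begin{proof}[Proof of Theorem \ref{conv}]
We may assume that $\diam K=1$ and $0\in K$. Let $B$ and $T$ be given by Theorem \ref{main}, with $\|T\|\le M$, where $M=M(d,\eps)\ge1$. We first add nodes so as to leave no large holes.

Let $r=A/n$, where $A\ge1$ will be chosen below, and let $Z$ be a maximal subset of $K$ whose points are at least $r$ apart. Let $Z_0$ consist of the points of $Z$ at distance at least $r/2$ from $B$, and put $B_n=B\cup Z_0$. Every point of $K$ lies within $3r/2$ of $B_n$.

With $\mu=2\lfloor n/(4d)\rfloor+1$, the function
\[
q_y(z)=\left(\frac{\sin(\mu\arcsin|z-y|)}{\mu|z-y|}\right)^{2d}
\]
is a polynomial in $z$ of degree at most $n$. It satisfies $q_y(y)=1$ and
\[
0\le q_y(z)\le\min\big\{1,\big(4d/(n|z-y|)\big)^{2d}\big\},\qquad y,z\in K .
\]
Counting the points of $Z$ in dyadic shells around $z$, we get
\[
\sum_{y\in Z,\ |z-y|\ge r/2}q_y(z)\le C_dA^{-2d}\le\frac1{2(1+M)}
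\]
for a suitable $A=A(d,\eps)$. At most one point of $Z$ is missing from this sum. For $g\in\ell^\infty(B_n)$, define
\[
T'g=T(g|_B)+\sum_{y\in Z_0}\big(g(y)-T(g|_B)(y)\big)q_y .
\]
Then $\|T'\|\le2M+3/2$, and $|T'g-g|\le\frac12\|g\|_\infty$ on $B_n$. If $R$ denotes restriction to $B_n$, it follows that $T''=T'(RT')^{-1}$ is an interpolation operator of degree $n$ for $B_n$, of norm at most $7M$.

Let $\mathcal E$ be Whitney's linear extension operator from $B_n$ to $\R^d$. It does not increase supremum norms, and it increases Lipschitz constants by at most a factor $C_d$ \cite[Chapter VI, \S2]{St}. Let $J:C([-1,1]^d)\to\cP_n$ be a tensor product of Jackson operators, so that $\|J\|\le1$ and $\|JF-F\|\le C_d\Lip(F)/n$. Put $Q=J\mathcal E$. For a Lipschitz function $f$ on $K$, the difference $f-\mathcal ERf$ vanishes on $B_n$. Hence
\[
\|f-QRf\|_K\le C_dA\Lip(f)/n .
\]

Now let $T_ng=Qg+T''(g-RQg)$. This is an interpolation operator for $B_n$ with $\|T_n\|\le1+14M$, and
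\[
\|f-T_nRf\|_K\le(1+7M)\|f-QRf\|_K .
\]
This proves both estimates. Property (CI) follows because the Lipschitz functions are dense in $C(K)$.
\end{proof}

Our results also show that a space of polynomials is always as far from a Hilbert space as a subspace of $L^p$ of its dimension can be \cite{Le}. Consequently, no choice of measure can make the constant in Nikolskii's inequality smaller than its classical order.

\begin{corollary}
Give $\cP_n|_K$ the norm of $L^p(\nu)$, where $\nu$ has support $K$ and $1\le p<\infty$, or the supremum norm if $p=\infty$. Then it has a $C(d,\eps)$-complemented subspace that is $C(d,\eps)$-isomorphic to the space $\ell^p$ of dimension $\lfloor(1-\eps)N_n\rfloor$. If $\nu$ is a probability measure and $2\le p<\infty$, there is a nonzero $P\in\cP_n|_K$ with
\[
\|P\|_{L^p(\nu)}\ge c_d\,N_n^{1/2-1/p}\,\|P\|_{L^2(\nu)} .
\]
\end{corollary}

\begin{proof}
Discard nodes until $|B|=\lfloor(1-\eps)N_n\rfloor$. Then $TR$ is a projection onto the range of $T$, and $T$ is an isomorphism onto its range, with the required bounds. For the last statement, take $\eps=1/2$; we may assume $N_n\ge2$. If $\|P\|_{L^p(\nu)}\le\Lambda\|P\|_{L^2(\nu)}$ on $\cP_n$, then $\cP_n|_K$ is $\Lambda$-isomorphic to a Hilbert space. The Banach--Mazur distance from $\ell^p(B)$ to a Hilbert space is $|B|^{1/2-1/p}$, so $\Lambda\ge c_dN_n^{1/2-1/p}$.
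\end{proof}

Theorem \ref{main} and Remark \ref{rem:lower} place the best exponent of $1/\eps$ between $1$ and $(d+5)/2$, and we do not know its value. Also, our nodes are not explicit and they depend on $\eps$. On the interval, the Chebyshev nodes serve for all $\eps$ at once. Our argument does not decide whether this persists in general.

\begin{question}
Does every compact set $K\subseteq\C^d$ contain sets $B_n$ with $|B_n|=N_n$ which, for each $\eps>0$, have uniformly bounded interpolation operators of degree $\lfloor(1+\eps)n\rfloor$?
\end{question}

\end{document}
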